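\documentclass{amsart}
\usepackage{enumerate}
\usepackage{amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defi}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\N}{\mathbb N}
\newcommand{\Ex}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\tr}{\operatorname{tr}}

\title[Complemented subspaces of $\ell_\infty(E)$]{Stalkwise Gelfand numbers and the complemented subspaces of $\ell_\infty(E)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Lindenstrauss proved that every infinite-dimensional complemented subspace of $\ell_\infty$ is isomorphic to $\ell_\infty$. We obtain a vector-valued version of this theorem for every super-reflexive space $E$. A complemented subspace of $\ell_\infty(E)$ either contains a complemented copy of $\ell_\infty(\ell_2)$ or is the direct sum of a super-reflexive space and an injective space. No lattice structure or approximation property is assumed. In particular, $\ell_\infty(\ell_2)$ has exactly four infinite-dimensional complemented subspaces up to isomorphism. The proof combines a Gaussian selection argument with a stalkwise version of the Gelfand numbers, which becomes submultiplicative when the powers of an operator are lifted to a space of paths. We deduce a parallel dichotomy for $L_1(\mu,E)$ and identify the maximal ideal of operators on $\ell_\infty(\ell_2)$.
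\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

An infinite-dimensional Banach space is \emph{prime} if it is isomorphic to each of its infinite-dimensional complemented subspaces. Lindenstrauss showed that $\ell_\infty$ is prime \cite{Lindenstrauss1967}. This can be deduced from Rosenthal's theorem that an operator on $\ell_\infty$ either is weakly compact or fixes a copy of $\ell_\infty$ \cite{Rosenthal1970}. Complete lists of complemented subspaces are rare, particularly for nonseparable spaces; see \cite{JKS2016} for some of them.

Li, Luo, Wu and Zhou \cite{LLWZ2026} recently answered a question of Kucher by proving that $\ell_\infty(E)$ is a Grothendieck space with Pe{\l}czy\'nski's property $(V)$ whenever $E$ is super-reflexive. Rosenthal's theorem therefore holds on $\ell_\infty(E)$, and each nonreflexive complemented subspace contains $\ell_\infty$. In the scalar case this determines the subspace. In the vector-valued case it does not. It even leaves open whether a complemented subspace with the Dunford--Pettis property must be injective.

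Earlier structural results concern classical summands. The spaces $\ell_\infty(\ell_p)$ and $\ell_\infty(L_p)$ are primary \cite{CKL1977,Wark2007,Acuaviva2026}, which describes one side of each decomposition. The work closest to ours deals with the separable space $(\bigoplus_n\ell_2^n)_{c_0}$. Bourgain, Casazza, Lindenstrauss and Tzafriri classified its complemented subspaces \cite{BCLT1985}, and the closed ideals of operators on this space and on its dual were determined in \cite{LLR2004,LSZ2006}. Our first theorem needs no structure on the summand beyond super-reflexivity, and no weak-$*$ continuity of the projection.

\begin{thm}\label{thm:main}
Let $E$ be a separable super-reflexive Banach space and let $X$ be a complemented subspace of $\ell_\infty(E)$. Exactly one of the following holds:
\begin{enumerate}[\rm (i)]
\item $X$ is super-reflexive;
\item $X\cong R\oplus\ell_\infty$ with $R$ super-reflexive;
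\item $X$ contains a complemented copy of $\ell_\infty(\ell_2)$.
\end{enumerate}
Moreover, every infinite-dimensional complemented subspace of $\ell_\infty(\ell_2)$ is isomorphic to exactly one of
\[
\ell_2,\qquad \ell_\infty,\qquad \ell_2\oplus\ell_\infty,\qquad \ell_\infty(\ell_2).
\]
\end{thm}

Reflexivity of $E$ would not suffice. For $E=(\bigoplus_n\ell_1^n)_{\ell_2}$, the space $\ell_\infty(E)$ contains a complemented copy of $\ell_1$, which lies in none of the three classes. We do not classify the spaces within class (iii) when $E$ is not Hilbertian, even for $E=\ell_p$.

Separability serves only to identify the injective summand. The underlying result holds for arbitrary densities and index sets.

\begin{thm}\label{thm:general}
Let $E$ be a super-reflexive Banach space, let $\Gamma$ be a set, and let $X$ be a complemented subspace of $\ell_\infty(\Gamma,E)$. Then $X$ contains no complemented copy of $\ell_\infty(\ell_2)$ if and only if
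\[
X\cong R\oplus Y,
\]
where $R$ is super-reflexive and $Y$ is injective.
\end{thm}

By duality, a complemented subspace of $L_1(\mu,E)$ either contains a complemented copy of $(\bigoplus_n\ell_2^n)_{\ell_1}$ or is the sum of a super-reflexive space and a complemented subspace of a scalar $L_1$-space (Corollary~\ref{cor:L1}).

The proof has two parts. We first show that, if $X$ has no complemented copy of $\ell_\infty(\ell_2)$, then a projection onto $X$ is the sum of an operator factoring through a super-reflexive space and an operator $S$ with the following property. Each row of $S$ becomes small when a bounded number of linear conditions is imposed on every coordinate. This part uses idempotence in an essential way.

The second part turns this information into a factorization through a scalar $\ell_\infty$-space. The obstacle is that projections of corank $k$ in $E$ may have large norms. We lift the rows of $S^j$ to the space indexed by paths of length $j$ in $\Gamma$. There the error decays exponentially in $j$, whereas the number of conditions grows only linearly. This is why no approximation property is needed.

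Section~\ref{sec:prelim} collects known results and constructs control measures. Section~\ref{sec:euclid} produces complemented copies of $\ell_\infty(\ell_2)$. The stalkwise Gelfand numbers are introduced in Section~\ref{sec:general}, where Theorem~\ref{thm:general} is proved. Section~\ref{sec:main} contains the proof of Theorem~\ref{thm:main} and the applications.

\textbf{Scalar convention.} All Banach spaces are real, and all operators are bounded and linear. We write $B_X$ for the closed unit ball, $I$ for an identity operator, and $\cong$ for isomorphism. A space is \emph{injective} if it is isomorphic to a complemented subspace of some $\ell_\infty(\Lambda)$.

\section{Preliminaries}\label{sec:prelim}

Fix a super-reflexive space $E$ and a nonempty set $\Gamma$, and put $Z=\ell_\infty(\Gamma,E)$. By Pisier's renorming theorem \cite{Pisier1975}, we may assume that for some $p\in(1,2]$ and $C_0\ge1$,
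\[
\|x+y\|^p+\|x-y\|^p\le2\|x\|^p+C_0\|y\|^p,\qquad x,y\in E.
\]
For each $x\in E$ fix $Jx\in B_{E^*}$ with $Jx(x)=\|x\|$. If $Jx(y)=0$, then $\|x-y\|\ge\|x\|$. Hence
\begin{equation}\label{eq:smooth}
\|x+y\|^p\le\|x\|^p+C_0\|y\|^p,\qquad y\in\ker Jx.
\end{equation}
Choose $q\in[2,\infty)$ such that $E$ and $E^*$ have cotype $q$, and set
\[
r=2q,\qquad s=2r.
\]

For an operator $u:\ell_2^N\to F$, let $\ell(u)=(\Ex\|\sum_ig_iue_i\|^2)^{1/2}$, where the $g_i$ are independent standard Gaussian variables. This is an ideal norm which dominates the operator norm. It equals the Hilbert--Schmidt norm when $F$ is a Hilbert space. We use three standard facts, for which \cite{TJ1989} is a general reference.

\begin{prop}\label{prop:gauss}
There is a constant $C$, depending only on $E$ and $q$, with the following properties.
\begin{enumerate}[\rm (i)]
\item If $u$ maps $\ell_2^N$ into $E$ or $E^*$, then $(\sum_i\|ub_i\|^q)^{1/q}\le C\ell(u)$ for every orthonormal basis $(b_i)$.
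\item For each $u:\ell_2^N\to E$ there is $v:\ell_2^N\to E^*$ with $\tr(v^*u)=\ell(u)$ and $\ell(v)\le C$.
\item If $u:\ell_2^N\to F$ and $G:\ell_2^k\to\ell_2^N$ is a standard Gaussian matrix, then
\[
(\Ex\|uG\|^s)^{1/s}\le C\bigl(\ell(u)+\sqrt k\,\|u\|\bigr).
\]
\end{enumerate}
\end{prop}

Here (i) is the cotype inequality and (ii) is the $K$-convexity of $E$ \cite{Pisier1982}. Part (iii) is Chevet's inequality combined with the equivalence of Gaussian moments. We also need the following splitting theorem; see \cite[Theorem~2.c.13]{LT1977} as well.

\begin{thm}[Edelstein--Wojtaszczyk \cite{EW1976}]\label{thm:EW}
Suppose that every operator from $X_1$ to $X_2$ is strictly singular. Then every complemented subspace of $X_1\oplus X_2$ is isomorphic to $Y_1\oplus Y_2$, where $Y_i$ is complemented in $X_i$.
\end{thm}

The hypothesis holds when $X_1$ is an $\ell_\infty(\Lambda)$ or an $L_1$-space and $X_2$ is reflexive, by the Dunford--Pettis property of $X_1$.

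A \emph{measure on $\Gamma$} will mean a finitely additive probability defined on all subsets of $\Gamma$. We identify it with a state on $\ell_\infty(\Gamma)$ and with a regular Borel probability on $\beta\Gamma$. A set $\Omega\subset\Gamma$ corresponds to the clopen set $\overline\Omega\subset\beta\Gamma$, and $\one_\Omega$ also denotes the associated multiplication operator. Rosenthal's lemma \cite{Rosenthal1970} states that, given measures $\mu_j$, disjoint sets $V_j\subset\Gamma$ and $\eta>0$, one can pass to a subsequence for which $\mu_j(\bigcup_{i\ne j}V_i)<\eta$ for all $j$.

For $z\in Z$ and a measure $\lambda$, write
\[
|z|=(\|z_\gamma\|)_{\gamma\in\Gamma},\qquad \|z\|_\lambda=\Bigl(\int|z|^r\,d\lambda\Bigr)^{1/r}.
\]
Let $Z_\lambda$ be the Hausdorff completion of $Z$ for this seminorm. A similar completion is used in \cite{LLWZ2026}. Since $\lambda$ is a weak-$*$ limit of finitely supported measures, $Z_\lambda$ embeds isometrically into an ultrapower of $\ell_r(E)$. Thus $Z_\lambda$ is super-reflexive.

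The next lemma is Pisier's factorization theorem for operators on $C(K)$ \cite{Pisier1986}, adapted to $Z$. We repeat his argument.

\begin{lem}\label{lem:control}
Let $F$ have cotype $\rho<\infty$ and let $T:Z\to F$. There is a measure $\lambda$ such that
\[
\|Tz\|\le C\|T\|\Bigl(\int|z|^{2\rho}\,d\lambda\Bigr)^{1/(2\rho)},\qquad z\in Z,
\]
where $C$ depends only on $F$ and $\rho$.
\end{lem}

\begin{proof}
Assume that $T\ne0$. Call a finite family $(z^i)$ admissible if $\sum_i|z^i|\le1$, and let $M$ be the supremum of $(\sum_i\|Tz^i\|^\rho)^{1/\rho}$ over such families. Cotype gives $M\le C\|T\|$. For each $n$ choose an admissible family $(z^{n,i})_i$ and functionals $f_{n,i}\in F^*$ with $\sum_i\|f_{n,i}\|^{\rho'}\le1$, so that $\sum_if_{n,i}(Tz^{n,i})\to M$. The functionals
\[
\lambda_n(a)=M^{-1}\sum_if_{n,i}\bigl(T(az^{n,i})\bigr),\qquad a\in\ell_\infty(\Gamma),
\]
have norm at most one, and $\lambda_n(1)\to1$. A weak-$*$ cluster point $\lambda$ is therefore a state.

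If $z\in B_Z$, then $z$ and the vectors $(1-|z|)z^{n,i}$ form an admissible family. Hence $\|Tz\|^\rho+M^\rho|\lambda_n(1-|z|)|^\rho\le M^\rho$, and in the limit
\[
\|Tz\|^\rho\le\rho M^\rho\int|z|\,d\lambda,\qquad z\in B_Z.
\]
Now let $\int|z|^{2\rho}d\lambda\le1$. Put $\Omega_0=\{|z|\le1\}$ and $\Omega_j=\{2^{j-1}<|z|\le2^j\}$ for $j\ge1$. Then $\lambda(\Omega_j)\le2^{-2\rho(j-1)}$, so $\|T\one_{\Omega_j}z\|\le\rho^{1/\rho}M2^{2-j}$. Summing over $j$ proves the lemma.
\end{proof}

If $T$ is an operator with values in $Z$, its \emph{rows} are the $E$-valued operators $T_\gamma x=(Tx)_\gamma$. For $T:Z\to Z$, Lemma~\ref{lem:control} provides a constant $C_T\ge1$ and \emph{control measures} $\lambda_\gamma$ such that
\begin{equation}\label{eq:control}
\|T_\gamma z\|\le C_T\|z\|_{\lambda_\gamma},\qquad \gamma\in\Gamma,\ z\in Z.
\end{equation}

The easy implication of Theorem~\ref{thm:general} rests on the following observation.

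\begin{lem}\label{lem:exclusion}
The identity of $\ell_\infty(\ell_2)$ cannot be written as $W+K$, where $W$ is weakly compact and $K$ factors through some $\ell_\infty(\Lambda)$.
\end{lem}

\begin{proof}
Suppose that it can, and let $\iota_n$ and $\pi_n$ be the coordinate embeddings and projections. The Dunford--Pettis property of $\ell_\infty(\Lambda)$ makes $\pi_nK\iota_n$ compact. Hence $\|W\iota_n\|\ge1$, and there are unit vectors $\xi_n\in\ell_2$ with $\|W\iota_n\xi_n\|\ge1/2$. The sequence $(\iota_n\xi_n)$ is equivalent to the unit vector basis of $c_0$. This is a contradiction, since weakly compact operators on $c_0$ are compact.
\end{proof}

\section{Euclidean subspaces on sets of small measure}\label{sec:euclid}

We begin with a finite-dimensional criterion for factoring the identity of $\ell_\infty(\ell_2)$.

\begin{defi}\label{def:fix}
An operator $T:Z\to Z$ \emph{fixes Euclidean spaces on small sets} if there is $L<\infty$ with the following property. For every $k\in\N$, every measure $\lambda$ and every $\delta>0$, there are $\gamma\in\Gamma$, $\Omega\subset\Gamma$, $A:\ell_2^k\to Z$ and $B:E\to\ell_2^k$ such that
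\[
\lambda(\Omega)<\delta,\qquad A=\one_\Omega A,\qquad \|A\|,\|B\|\le L,\qquad \|BT_\gamma A-I\|\le\tfrac12.
\]
\end{defi}

\begin{lem}\label{lem:gluing}
If $T$ fixes Euclidean spaces on small sets, then the identity of $\ell_\infty(\ell_2)$ factors through $T$.
\end{lem}

\begin{proof}
Choose $\eta>0$ with $2C_TL^2(3\eta)^{1/r}\le1/4$. We select $\gamma_k,\Omega_k,A_k,B_k$ successively, as in Definition~\ref{def:fix} for dimension $k$, and write $\mu_k=\lambda_{\gamma_k}$. By testing against the average of the earlier $\mu_i$, we arrange that $\mu_i(\Omega_k)<2^{-k}\eta$ for $i<k$. The closed sets
\[
F_k=\overline{\Omega_k}\setminus\bigcup_{l>k}\overline{\Omega_l}\subset\beta\Gamma
\]
are then pairwise disjoint, and $\mu_k(\overline{\Omega_k}\setminus F_k)<\eta$.

Next we separate a subsequence of these sets by clopen sets. Put $\N_0=\N$, and suppose that an infinite set $\N_{j-1}$ has been chosen. Take finitely many, but more than $2^j/\eta$, of the sets $F_k$ with $k\in\N_{j-1}$, and give them disjoint clopen neighbourhoods. Each $\mu_l$ assigns mass less than $2^{-j}\eta$ to one of these neighbourhoods. Hence there are $k_j\in\N_{j-1}$, a set $U_j\subset\Gamma$ and an infinite set $\N_j\subset\N_{j-1}\cap(k_j,\infty)$ such that
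\[
F_{k_j}\subset\overline{U_j},\qquad \mu_l(U_j)<2^{-j}\eta\quad(l\in\N_j).
\]
The sets $V_j=U_j\setminus\bigcup_{i<j}U_i$ are disjoint, and $\mu_{k_j}(\Omega_{k_j}\setminus V_j)<2\eta$. By Rosenthal's lemma we may also assume that $\mu_{k_j}(\bigcup_{i\ne j}V_i)<\eta$.

Let $H=(\bigoplus_j\ell_2^{k_j})_{\ell_\infty}$. For $\xi\in H$, define $\mathbf A\xi\in Z$ to agree with $A_{k_j}\xi_j$ on $V_j$ and to vanish off $\bigcup_jV_j$. For $z\in Z$, put $\mathbf Bz=(B_{k_j}z_{\gamma_{k_j}})_j\in H$. If $\|\xi\|\le1$, then $\mathbf A\xi-A_{k_j}\xi_j$ has norm at most $2L$ and is supported on a set of $\mu_{k_j}$-measure less than $3\eta$. It follows from \eqref{eq:control} that
\[
\|\mathbf BT\mathbf A-I\|\le\tfrac12+2C_TL^2(3\eta)^{1/r}\le\tfrac34.
\]
Thus the identity of $H$ factors through $T$.

It remains to note that $\ell_\infty(\ell_2)$ is complemented in $H$. Split the indices $j$ into infinitely many infinite sets. On each of them, truncation embeds $\ell_2$ isometrically, and the weak limit along a free ultrafilter is a contractive left inverse.
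\end{proof}

For projections, the criterion can be verified by means of a probabilistic substitute for weakly null sequences. A \emph{random vector} will be a symmetric $B_Z$-valued random variable on a finite probability space. We call a random vector $z$ \emph{$(\lambda,\delta)$-small} if
\[
\Ex\|z\|_\lambda\le\delta\qquad\text{and}\qquad\Ex|\phi(z)|\le\delta\quad\text{for all }\phi\in B_{Z^*}.
\]
Two such conditions are implied by a third one: take the average of the two measures and half of the smaller $\delta$.

\begin{prop}\label{prop:small}
Let $P$ be a projection on $Z$ which does not fix Euclidean spaces on small sets. For every $\varepsilon>0$ there are a measure $\lambda$ and $\delta>0$ such that
\[
\Ex\|P_\gamma z\|\le\varepsilon
\]
for all $\gamma\in\Gamma$ and all $(\lambda,\delta)$-small random vectors $z$.
\end{prop}

\begin{proof}
Assume that the conclusion fails for some $\varepsilon$, and let $X=P(Z)$. We shall verify Definition~\ref{def:fix}. Below, $C$ denotes varying constants that depend only on $E$, $q$ and $P$, and $\lambda_\gamma$ are the control measures of $P$.

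\emph{Step 1: random vectors in the range.} For a measure $\lambda$, define a measure $\lambda'$ by $\lambda'(a)=\int\lambda_\beta(a)\,d\lambda(\beta)$. By \eqref{eq:control}, $\|Pz\|_\lambda\le C_P\|z\|_{\lambda'}$. So $x=Pz/\|P\|$ is $(\lambda,\delta)$-small whenever $z$ is $(\lambda',\delta/C_P)$-small. Consequently, for every $(\lambda,\delta)$ there are $\gamma\in\Gamma$ and an $X$-valued $(\lambda,\delta)$-small random vector $x$ with
\begin{equation}\label{eq:large-row}
\Ex\|x_\gamma\|\ge\varepsilon/\|P\|.
\end{equation}

\emph{Step 2: an extremal choice.} We claim that for every $M\ge1$, every measure $\lambda$ and every $\delta>0$, there are $N\in\N$, $\gamma\in\Gamma$ and $u:\ell_2^N\to X$ such that the numbers $w_\beta=\ell(u_\beta)+M\|u_\beta\|$ satisfy
\begin{equation}\label{eq:extremal}
\ell(u_\gamma)=1,\quad w_\gamma\le C,\quad\int w_\beta^s\,d\lambda_\gamma(\beta)\le C,\quad\int\ell(u_\beta)\,d\lambda(\beta)\le C\delta.
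\end{equation}

Given an $X$-valued random vector $x$, take independent copies $x^1,\dots,x^N$ and define a random operator $u:\ell_2^N\to X$ by $ue_i=x^i$. Set
\[
a_N=\inf_{(\nu,\sigma)}\ \sup_{x,\gamma}\ \bigl(\Ex\,\ell(u_\gamma)^s\bigr)^{1/s},
\]
where the supremum runs over all $\gamma\in\Gamma$ and all $X$-valued $(\nu,\sigma)$-small $x$. Clearly $a_N\le N$. By \eqref{eq:large-row} and Proposition~\ref{prop:gauss}(i), $a_N\ge\varepsilon N^{1/q}/C$. Fix $N$ with $a_N\ge M^2$, and put
\[
\delta'=\min\{(N2^N)^{-s},(\delta/N)^s\}.
\]
Choose $(\nu,\sigma)$ for which the supremum is at most $2a_N$. Passing to a condition that implies both $(\nu,\sigma)$-smallness and $(\lambda,\delta')$-smallness, we obtain $\gamma$ and an $X$-valued $(\lambda,\delta')$-small $x$ with
\begin{equation}\label{eq:two-sided}
\bigl(\Ex\,\ell(u_\gamma)^s\bigr)^{1/s}\ge a_N/2,\qquad
\bigl(\Ex\,\ell(u_\beta)^s\bigr)^{1/s}\le2a_N\quad(\beta\in\Gamma).
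\end{equation}

We show that the operator norms $\|u_\beta\|$ are much smaller than $a_N$. Fix $\beta$, and write $y_i=x^i_\beta$ and $y_D=\sum_{i\in D}y_i$ for $D\subset[N]=\{1,\dots,N\}$. Let
\[
\eta=\sum_{D\subset[N]}\ \sum_{i\notin D}|Jy_D(y_i)|.
\]
For $i\notin D$, the functional $Jy_D$ is independent of $y_i$. Thus $\Ex\eta\le N2^N\delta'$. Since $\eta\le N2^N$, we get $\Ex\eta^s\le1$.

If a choice of signs $\theta$ is constant on $D$, then applying $Jy_D$ gives
\[
\|y_D\|\le\Bigl\|\sum_i\theta_iy_i\Bigr\|+\eta.
\]
In particular, $\|y_D\|\le\|y_{[N]}\|+\eta$ for every $D$. Applied to the two level sets of an arbitrary $\theta$, the same inequality gives $\|y_{[N]}\|\le2\|\sum_i\theta_iy_i\|+2\eta$. The average of $\|\sum_i\theta_iy_i\|$ over $\theta$ is at most $\sqrt{\pi/2}\,\ell(u_\beta)$. Therefore
\[
\sup_{\|\alpha\|_\infty\le1}\|u_\beta\alpha\|\le2\max_D\|y_D\|\le6\bigl(\ell(u_\beta)+\eta\bigr).
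\]
If $\|\alpha\|_2\le1$ and $t>0$, the coordinates with $|\alpha_i|>t$ have $\ell_1$-norm at most $1/t$. Hence $\|u_\beta\|\le6t(\ell(u_\beta)+\eta)+1/t$. With $t=a_N^{-1/2}$, this yields
\[
(\Ex\|u_\beta\|^s)^{1/s}\le19\sqrt{a_N},\qquad\text{and so}\qquad(\Ex w_\beta^s)^{1/s}\le21a_N.
\]

Finally, $m=\int\ell(u_\beta)\,d\lambda(\beta)$ satisfies $m\le\sum_i\|x^i\|_\lambda\le N$. Thus $\Ex m^s\le N^s\delta'\le\delta^s$. Together with \eqref{eq:two-sided}, these estimates give
\[
\Ex\Bigl[a_N^s+w_\gamma^s+\int w_\beta^s\,d\lambda_\gamma(\beta)+(m/\delta)^s\Bigr]\le C\,\Ex\,\ell(u_\gamma)^s.
\]
At some sample point the inequality holds without the expectations, and there $\ell(u_\gamma)>0$. Dividing $u$ by $\ell(u_\gamma)$ proves \eqref{eq:extremal}.

\emph{Step 3: Gaussian compression.} This step follows the methods of Figiel and Tomczak-Jaegermann \cite{FT1979} and of Benyamini and Gordon \cite{BG1981}. Fix $k$, $\lambda$ and $\delta$. Let $n$ be large in terms of $k$, and let $M\ge\sqrt k$ be large in terms of $n$. Take $u$ and $\gamma$ as in \eqref{eq:extremal}. By Proposition~\ref{prop:gauss}(ii), there is $v_0:\ell_2^N\to E^*$ with $\tr(v_0^*u_\gamma)=1$ and $\ell(v_0)\le C$.

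Choose an orthonormal basis $(b_i)$ such that each $b_i$ maximizes $\|v_0b\|$ among the unit vectors orthogonal to $b_1,\dots,b_{i-1}$. Let $v$ be the composition of $v_0$ with the orthogonal projection onto $\operatorname{span}\{b_i:i>n\}$. The numbers $\|v_0b_i\|$ decrease, so Proposition~\ref{prop:gauss}(i) and the bound $\|u_\gamma\|\le C/M$ give
\[
\|v\|\le Cn^{-1/q},\qquad\ell(v)\le C,\qquad\tau:=\tr(v^*u_\gamma)\ge1-Cn/M\ge\tfrac12.
\]
Also $\|v^*u_\gamma\|_{HS}\le\|v\|\,\ell(u_\gamma)\le Cn^{-1/q}$.

Let $G:\ell_2^k\to\ell_2^N$ be a standard Gaussian matrix, and set $h(\beta)=\|u_\beta G\|$. Each entry of $G^*v^*u_\gamma G-\tau I$ has mean zero and variance at most $2\|v^*u_\gamma\|_{HS}^2$. Using this, Proposition~\ref{prop:gauss}(iii) and $\Ex h(\beta)\le k\,\ell(u_\beta)$, we find
\begin{gather*}
\Ex\|G^*v^*u_\gamma G-\tau I\|\le Ckn^{-1/q},\qquad\Ex\|vG\|\le C,\\
\Ex\int h^s\,d\lambda_\gamma\le C,\qquad\Ex\int h\,d\lambda\le Ck\delta.
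\end{gather*}
The expectation commutes with the measures because $h$ and $h^s$ are Bochner integrable in $\ell_\infty(\Gamma)$. By Markov's inequality, we can fix $G$ for which all four quantities are at most five times these bounds. Put $B=\tau^{-1}G^*v^*$, so that $\|B\|\le C$. Since $u$ takes values in $X$, we have $P_\gamma u=u_\gamma$. For large $n$ it follows that
\[
\|BP_\gamma uG-I\|\le\tfrac14.
\]

For $t\ge1$, let $\Omega=\{t^{-1}\le h\le t\}$ and $A=\one_\Omega uG$. Then $\|A\|\le t$. Off $\Omega$ we have $h\le(1+h^2)/t$. Since $s=2r$, inequality \eqref{eq:control} gives
\[
\|BP_\gamma(uG-A)\|\le\frac Ct\Bigl(\int(1+h^2)^r\,d\lambda_\gamma\Bigr)^{1/r}\le\frac Ct.
\]
We can therefore fix $t$, independently of $k$, $\lambda$ and $\delta$, so that $\|BP_\gamma A-I\|\le1/2$. Moreover, $\lambda(\Omega)\le t\int h\,d\lambda\le Ctk\delta$. As $\delta$ is arbitrary, $P$ fixes Euclidean spaces on small sets. This contradicts the hypothesis.
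\end{proof}

\section{Proof of Theorem \ref{thm:general}}\label{sec:general}

A subspace of $\ell_\infty(\Lambda,E)$ has \emph{stalkwise codimension at most $k$} if it is of the form
\[
\mathcal G=\{z:\ z_i\in G_i\text{ for all }i\in\Lambda\},
\]
where every $G_i\subset E$ is a closed subspace of codimension at most $k$. Such a subspace is invariant under the operators $\one_\Omega$, and stalkwise codimensions are subadditive under intersections.

Choose an Auerbach basis of each $E/G_i$, and lift it to $E$ without increasing norms. This gives a projection $Q$ on $\ell_\infty(\Lambda,E)$ with kernel $\mathcal G$, together with a factorization
\begin{equation}\label{eq:auerbach}
Q=UV,\qquad V:\ell_\infty(\Lambda,E)\to\ell_\infty(\Lambda,\ell_\infty^k),\qquad\|V\|\le1,\quad\|U\|\le k.
\end{equation}
Both $U$ and $V$ act coordinatewise, and we write $V=(V_i)_{i\in\Lambda}$.

\begin{defi}
The $k$-th \emph{stalkwise Gelfand number} of an operator $T$ defined on $\ell_\infty(\Lambda,E)$ is
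\[
c_k(T)=\inf\{\|T|_{\mathcal G}\|:\ \mathcal G\text{ has stalkwise codimension at most }k\}.
\]
\end{defi}

Clearly $|c_k(T)-c_k(T')|\le\|T-T'\|$. The next lemma extends the classical submultiplicativity of the Gelfand numbers. It is important in (ii) that the operators $S_i$ act on separate copies of their domain.

\begin{lem}\label{lem:gelfand}
\leavevmode
\begin{enumerate}[\rm (i)]
\item Every $\phi\in\ell_\infty(\Lambda,E)^*$ satisfies $c_1(\phi)=0$.
\item Let $T:\ell_\infty(\Lambda,E)\to E$, and let $S_i:\ell_\infty(\Lambda',E)\to E$, $i\in\Lambda$, be uniformly bounded. Define $\bigoplus_iS_i:\ell_\infty(\Lambda\times\Lambda',E)\to\ell_\infty(\Lambda,E)$ by $z\mapsto(S_iz(i,\cdot))_i$. Then
\[
c_{k+l}\Bigl(T\circ\bigoplus_iS_i\Bigr)\le c_k(T)\,\sup_ic_l(S_i).
\]
\end{enumerate}
\end{lem}

\begin{proof}
(i) Assume that $\|\phi\|=1$. Given $\eta>0$, choose $x$ in the unit ball with $\phi(x)>1-\eta$, and let $G_i=\ker Jx_i$. If $z\in B_{\mathcal G}$ and $t>0$, then \eqref{eq:smooth} gives
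\[
1-\eta+t\phi(z)\le\|x+tz\|\le1+C_0t^p.
\]
Hence $c_1(\phi)\le\eta/t+C_0t^{p-1}$. Let $\eta\to0$ and then $t\to0$.

(ii) Let $a>c_k(T)$, $b>\sup_ic_l(S_i)$ and $\eta>0$. Choose $\mathcal G$ of stalkwise codimension at most $k$ with $\|T|_{\mathcal G}\|\le a$, and take $Q=UV$ as in \eqref{eq:auerbach}. Each $V_iS_i$ consists of $k$ functionals. By (i), there is a subspace $\mathcal G^i\subset\ell_\infty(\Lambda',E)$ of stalkwise codimension at most $k+l$ on which $S_i$ has norm at most $b$ and $V_iS_i$ has norm at most $\eta$.

The conditions $z(i,\cdot)\in\mathcal G^i$, $i\in\Lambda$, define a subspace of $\ell_\infty(\Lambda\times\Lambda',E)$ of stalkwise codimension at most $k+l$. For $z$ in its unit ball, the vector $y=(S_iz(i,\cdot))_i$ satisfies $\|y\|\le b$ and $\|Qy\|\le k\eta$. Since $y-Qy\in\mathcal G$,
\[
\|Ty\|\le a(b+k\eta)+\|T\|k\eta.
\]
Letting $\eta\to0$ completes the proof.
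\end{proof}

\begin{prop}\label{prop:powers}
Let $S:Z\to Z$ satisfy $c_k(S_\gamma)\le1/4$ for all $\gamma\in\Gamma$. For every $j\in\N$ there is an operator $K_j:Z\to Z$ which factors through some $\ell_\infty(\Lambda)$ and satisfies
\[
\|S^j-K_j\|\le(1+jk)2^{-j}.
\]
\end{prop}

\begin{proof}
Define $S_\gamma^{(j)}:\ell_\infty(\Gamma^j,E)\to E$ recursively by
\[
S_\gamma^{(1)}=S_\gamma,\qquad S_\gamma^{(j+1)}=S_\gamma\circ\bigoplus_{\beta\in\Gamma}S_\beta^{(j)}.
\]
Let $\Delta_j:Z\to\ell_\infty(\Gamma^j,E)$ be the isometry $(\Delta_jz)(\beta_1,\dots,\beta_j)=z_{\beta_j}$. By induction and Lemma~\ref{lem:gelfand}(ii),
\[
S_\gamma^{(j)}\Delta_j=(S^j)_\gamma,\qquad\|S_\gamma^{(j)}\|\le\|S\|^j,\qquad c_{jk}(S_\gamma^{(j)})\le4^{-j}.
\]
For each $\gamma$ choose a subspace of stalkwise codimension at most $jk$ on which $S_\gamma^{(j)}$ has norm at most $2^{-j}$. Let $Q^\gamma=U^\gamma V^\gamma$ be the corresponding projection from \eqref{eq:auerbach}, and set
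\[
K_jz=\bigl(S_\gamma^{(j)}U^\gamma V^\gamma\Delta_jz\bigr)_{\gamma\in\Gamma}.
\]
All bounds are uniform in $\gamma$, so $K_j$ factors through $\ell_\infty(\Gamma\times\Gamma^j\times\{1,\dots,jk\})$. The row $(S^j-K_j)_\gamma=S_\gamma^{(j)}(I-Q^\gamma)\Delta_j$ has norm at most $(1+jk)2^{-j}$.
\end{proof}

Section~\ref{sec:euclid} gives information only on sets of small measure. We remove the remaining part of the operator by a splitting in the manner of Kadec and Pe{\l}czy\'nski \cite{KP1962}.

\begin{lem}\label{lem:split}
Let $T:Z\to Z$, let $\lambda$ be a measure, and let $\delta>0$. Suppose that $c_k(T_\gamma\one_\Omega)\le\varepsilon$ whenever $\gamma\in\Gamma$ and $\lambda(\Omega)<\delta$. Then $T=S+W$, where $W$ factors through $Z_\lambda$ and $c_k(S_\gamma)\le\varepsilon$ for all $\gamma$.
\end{lem}

\begin{proof}
Put $t=2/\delta$ and fix $\gamma$. The Hahn decomposition of $\lambda_\gamma-t\lambda$ gives a Borel set $D\subset\beta\Gamma$ with $\lambda(D)\le1/t$ such that $\lambda_\gamma\le t\lambda$ off $D$. By regularity, there are sets $\Omega_n\subset\Gamma$ with $(\lambda+\lambda_\gamma)(\overline{\Omega_n}\mathbin{\triangle}D)\to0$.

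By \eqref{eq:control}, the operators $T_\gamma\one_{\Omega_n}$ converge in norm to an operator $S_\gamma$ with $\|S_\gamma\|\le\|T\|$. Since $\lambda(\Omega_n)<\delta$ for large $n$, we have $c_k(S_\gamma)\le\varepsilon$. Moreover,
\[
\|(T_\gamma-S_\gamma)z\|\le C_T\Bigl(\int_{\beta\Gamma\setminus D}|z|^r\,d\lambda_\gamma\Bigr)^{1/r}\le C_Tt^{1/r}\|z\|_\lambda.
\]
Let $S$ be the operator with rows $S_\gamma$. Then $W=T-S$ satisfies $\|Wz\|\le C_Tt^{1/r}\|z\|_\lambda$, so it factors through $Z_\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Suppose first that $X\cong R\oplus Y$, with $R$ super-reflexive and $Y$ injective. Then the identity of every complemented subspace of $X$ is the sum of a weakly compact operator and an operator factoring through some $\ell_\infty(\Lambda)$. By Lemma~\ref{lem:exclusion}, no such subspace is isomorphic to $\ell_\infty(\ell_2)$.

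Conversely, assume that $X$ contains no complemented copy of $\ell_\infty(\ell_2)$, and let $P$ be a projection of $Z$ onto $X$. By Lemma~\ref{lem:gluing}, $P$ does not fix Euclidean spaces on small sets. Let $(\lambda,\delta)$ be given by Proposition~\ref{prop:small} for $\varepsilon=1/4$. Choose $N$ with $(C_0N)^{1/p}\le\delta N$, and set $k=2^N$. We claim that
\begin{equation}\label{eq:claim}
c_k(P_\gamma\one_\Omega)\le\tfrac14\qquad\text{whenever }\gamma\in\Gamma\text{ and }\lambda(\Omega)<\delta^r.
\end{equation}

If this fails for some $\gamma$ and $\Omega$, we can successively choose $z^1,\dots,z^N\in B_Z$, supported on $\Omega$, such that $\|P_\gamma z^l\|>1/4$ and
\[
z^l_\beta\in\ker J\Bigl(\sum_{i<l}\theta_iz^i_\beta\Bigr)\qquad\text{for all }\beta\in\Gamma\text{ and all signs }\theta_i.
\]
Indeed, these requirements define a subspace of stalkwise codimension at most $2^{l-1}$. Repeated use of \eqref{eq:smooth} gives $\|\sum_i\theta_iz^i\|\le(C_0N)^{1/p}\le\delta N$ for all signs. Hence $\sum_i|\phi(z^i)|\le\delta N$ for every $\phi\in B_{Z^*}$. Also $\|z^i\|_\lambda\le\delta$. The random vector $z=\pm z^i$, with the sign and the index chosen uniformly, is therefore $(\lambda,\delta)$-small. But $\Ex\|P_\gamma z\|>1/4$, and this contradiction proves \eqref{eq:claim}.

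Lemma~\ref{lem:split} now gives $P=S+W$, where $W$ factors through $Z_\lambda$ and $c_k(S_\gamma)\le1/4$ for all $\gamma$. By Proposition~\ref{prop:powers}, we can fix $j$ with $\|P\|\,\|S^j-K_j\|<1$. For $x\in X$, iteration of $x=Sx+Wx$ yields
\[
x=S^jx+W'x,\qquad W'=(I+S+\dots+S^{j-1})W.
\]
Consequently,
\[
P(K_j+W')|_X=I_X-P(S^j-K_j)|_X
\]
is invertible on $X$. This operator factors through $\ell_\infty(\Lambda)\oplus Z_\lambda$, so $X$ is isomorphic to a complemented subspace of that sum. Since $Z_\lambda$ is super-reflexive, Theorem~\ref{thm:EW} gives the required decomposition.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that (iii) fails. Theorem~\ref{thm:general} gives $X\cong R\oplus Y$, with $R$ super-reflexive and $Y$ injective. Since $E$ is separable, $\ell_\infty(E)$ embeds into $\ell_\infty$. Hence $Y$ is isomorphic to a complemented subspace of $\ell_\infty$. By \cite{Lindenstrauss1967}, it is finite-dimensional or isomorphic to $\ell_\infty$. This gives (i) or (ii). These two cases exclude each other, and by Theorem~\ref{thm:general} both exclude (iii).

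Now let $E=\ell_2$. In case (iii), the spaces $X$ and $\ell_\infty(\ell_2)$ are complemented in each other. The latter is isomorphic to its own $\ell_\infty$-sum, so Pe{\l}czy\'nski's decomposition method gives $X\cong\ell_\infty(\ell_2)$.

In the other two cases we must identify a super-reflexive complemented subspace $R$ of $\ell_\infty(\ell_2)$. It has some cotype $\rho<\infty$. Applying Lemma~\ref{lem:control} to a projection onto $R$, we obtain a measure $\lambda$ such that, for $x\in R$,
\[
\|x\|^{2\rho}\le C\int|x|^{2\rho}\,d\lambda\le C\|x\|^{2\rho-2}\int|x|^2\,d\lambda.
\]
The norm of $R$ is thus equivalent to the Hilbertian norm $(\int|x|^2d\lambda)^{1/2}$. Being a reflexive subspace of $\ell_\infty$, the space $R$ is separable. So it is finite-dimensional or isomorphic to $\ell_2$, and the list follows.

The four spaces are distinguished by (i)--(iii) and by the Dunford--Pettis property, which $\ell_\infty$ has and $\ell_2\oplus\ell_\infty$ lacks.
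\end{proof}

We close with three applications. Recall that every infinite-dimensional super-reflexive space contains the spaces $\ell_2^n$ uniformly complemented \cite{FT1979,Pisier1982}.

\begin{cor}\label{cor:DP}
Let $E$ be super-reflexive and let $X$ be an infinite-dimensional complemented subspace of $\ell_\infty(\Gamma,E)$. The following are equivalent:
\begin{enumerate}[\rm (i)]
\item $X$ is injective;
\item $X$ has the Dunford--Pettis property;
\item $X$ has no infinite-dimensional reflexive complemented subspace;
\item $X$ does not contain the spaces $\ell_2^n$ uniformly complemented.
\end{enumerate}
If $\Gamma$ is countable and $E$ is separable, these conditions are equivalent to $X\cong\ell_\infty$.
\end{cor}

\begin{proof}
The implications (i)$\Rightarrow$(ii)$\Rightarrow$(iii) and (i)$\Rightarrow$(iv) are classical. Either (iii) or (iv) rules out a complemented copy of $\ell_\infty(\ell_2)$ and forces the summand $R$ in Theorem~\ref{thm:general} to be finite-dimensional. The last assertion follows as in the preceding proof.
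\end{proof}

\begin{cor}\label{cor:L1}
Let $E$ be super-reflexive.
\begin{enumerate}[\rm (i)]
\item A complemented subspace $X$ of a Bochner space $L_1(\mu,E)$ either contains a complemented copy of $(\bigoplus_n\ell_2^n)_{\ell_1}$ or is isomorphic to $R\oplus Y$, where $R$ is super-reflexive and $Y$ is complemented in a scalar $L_1$-space.
\item A complemented subspace of $C(K,E)$, with $K$ compact Hausdorff, either contains the spaces $\ell_2^n$ uniformly complemented or is an $\mathcal L_\infty$-space.
\end{enumerate}
\end{cor}

\begin{proof}
Write $\mathcal B(E,F)$ for the space of operators from $E$ to $F$. We use the identifications $L_1(\mu,E)=L_1(\mu)\widehat\otimes_\pi E$ and, for reflexive $F$, $C(K,F)^*=C(K)^*\widehat\otimes_\pi F^*$; see \cite{DU1977}.

(i) The space $L_1(\mu)^*$ is complemented in some $\ell_\infty(\Gamma)$. Hence $L_1(\mu,E)^*=\mathcal B(E,L_1(\mu)^*)$ is complemented in $\mathcal B(E,\ell_\infty(\Gamma))=\ell_\infty(\Gamma,E^*)$, and Theorem~\ref{thm:general} applies to $X^*$.

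Suppose first that $X^*$ is the sum of a super-reflexive space and an injective space. Then $X^{**}$ is complemented in the sum of a super-reflexive space and an $L_1$-space. Since $L_1(\mu)$ is complemented in its bidual, which is some $C(K)^*$, the space $X$ is complemented in the dual space $C(K,E^*)^*$. Thus $X$ is complemented in $X^{**}$, and Theorem~\ref{thm:EW} gives the second alternative.

Otherwise there are operators $A:(\bigoplus_n\ell_2^n)_{\ell_\infty}\to X^*$ and $B:X^*\to(\bigoplus_n\ell_2^n)_{\ell_\infty}$ with $BA=I$. Denote their components by $A_n$ and $B_n$, and let $a_n=A_n^*|_X$. Then $\sum_n\|a_nx\|\le\|A\|\|x\|$ for $x\in X$. Local reflexivity, applied to the range of $B_n^*$, gives operators $b_n:\ell_2^n\to X$ with
\[
\|b_n\|\le2\|B\|,\qquad a_nb_n=I,\qquad a_mb_n=0\quad(m<n).
\]
For each $n$ the series $\sum_m\|a_mb_n\|$ converges. Choose $n_1<n_2<\cdots$ with $\sum_{m\ge n_{j+1}}\|a_mb_{n_j}\|\le1/2$. The composition of $(\xi_j)\mapsto\sum_jb_{n_j}\xi_j$ with $x\mapsto(a_{n_j}x)_j$ is then within $1/2$ of the identity of $(\bigoplus_j\ell_2^{n_j})_{\ell_1}$. This gives the first alternative.

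(ii) Suppose that a complemented subspace $X$ of $C(K,E)$ does not contain the spaces $\ell_2^n$ uniformly complemented. By local reflexivity, neither does $X^*$. Since $C(K)^*$ is an $L_1$-space, (i) applies to $X^*$, and the summand $R$ must be finite-dimensional. Hence $X^{**}$ is injective, and $X$ is an $\mathcal L_\infty$-space by \cite{LR1969}.
\end{proof}

For Hilbertian summands the argument does not need idempotence. That the algebra below has only one maximal ideal also follows from the factorization property in \cite{Acuaviva2026}. The point here is the description of this ideal.

\begin{cor}\label{cor:ideal}
Let $\mathcal M$ be the norm closure of the set of operators $W+K$ on $\ell_\infty(\ell_2)$, where $W$ is weakly compact and $K$ factors through $\ell_\infty$. The identity of $\ell_\infty(\ell_2)$ factors through an operator $T$ on $\ell_\infty(\ell_2)$ if and only if $T\notin\mathcal M$. Thus $\mathcal M$ is the unique maximal ideal of $\mathcal B(\ell_\infty(\ell_2))$.
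\end{cor}

\begin{proof}
By Lemma~\ref{lem:exclusion}, $\mathcal M$ is the closure of a proper ideal, so it is proper. Suppose that the identity does not factor through $T$, and let $\varepsilon>0$. We claim that the hypothesis of Lemma~\ref{lem:split} holds for some $k$, $\lambda$ and $\delta$.

If not, then for all $n$, $\lambda$ and $\delta$ there are $\gamma$ and $\Omega$ with $\lambda(\Omega)<\delta$ and $c_{2n}(T_\gamma\one_\Omega)>\varepsilon$. Using Lemma~\ref{lem:gelfand}(i), we can successively choose coordinatewise orthogonal vectors $z^1,\dots,z^n$ in the unit ball, supported on $\Omega$, such that
\[
\|T_\gamma z^l\|>\varepsilon,\qquad|\langle T_\gamma z^l,T_\gamma z^i\rangle|<\frac{\varepsilon^2}{2n}\quad(i<l).
\]
The operator $A:e_i\mapsto z^i$ is a contraction, and $T_\gamma A$ has a left inverse of norm at most $2/\varepsilon$. Thus $T$ fixes Euclidean spaces on small sets, which contradicts Lemma~\ref{lem:gluing}.

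Lemma~\ref{lem:split} therefore gives $T=S+W$, with $W$ weakly compact and $c_k(S_\gamma)\le\varepsilon$. For each $\gamma$ choose a subspace of stalkwise codimension at most $k$ on which $S_\gamma$ has norm at most $2\varepsilon$. The associated projection $Q^\gamma$ in \eqref{eq:auerbach} can be taken coordinatewise orthogonal, so that $\|I-Q^\gamma\|\le1$. The operator with rows $S_\gamma Q^\gamma$ factors through $\ell_\infty$ and lies within $2\varepsilon$ of $S$. Since $\varepsilon$ is arbitrary, $T\in\mathcal M$.
\end{proof}

\end{document}
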